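\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Sph{\mathbb S}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\eps{\varepsilon}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\osc{\operatorname{osc}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}
\title[Type-I ancient solutions on spheres]{Type-I ancient solutions of Ricci flow on spheres and weighted Hopf foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an $m$-parameter family of inequivalent type-I ancient solutions to Ricci flow on $\Sph^{2m+1}$, all with positive curvature operator. One member is the collapsed solution of Bakas, Kong and Ni, and the others are inhomogeneous. Backward in time they collapse along a weighted Hopf vector field, whose orbits need not be closed. On $\Sph^3$ we prove, with no assumption of symmetry or non-collapsing, that these solutions and the round one are the only type-I ancient solutions. This completes the classification of three-dimensional type-I ancient solutions up to covering.
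\end{abstract}
\maketitle

\section{Introduction}

An ancient solution to Ricci flow is of \emph{type-I} if $|t|\sup|\Rm|$ stays bounded as $t\to-\infty$. It is \emph{collapsed} if there is no $\kappa>0$ for which it is $\kappa$-noncollapsed on all scales. We call two solutions \emph{equivalent} if they differ by a diffeomorphism, a parabolic rescaling and a translation of time. Starting from examples of Fateev \cite{Fa}, Bakas, Kong and Ni \cite{BKN} found five non-Einstein type-I solutions on $\Sph^{15}$, three on $\Sph^{4m+3}$ and one on $\Sph^{2m+1}$. The last one consists of Berger metrics. It is collapsed and has positive curvature operator.

Two lines of later work motivate this paper. The first concerns examples. Lu and Wang \cite{LW} and Pediconi and Sbiti \cite{PS} extended the collapsed solution to torus bundles. Sbiti \cite{Sb} classified the homogeneous ancient solutions on spheres and found a one-parameter family on $\Sph^{4m+3}$. In these works the flow reduces to an ODE system. Bourni, Buttsworth, Lafuente and Langford \cite{BBLL} constructed an inhomogeneous collapsed solution on each $\Sph^n$, $n\ge 3$, but it is of type-II. To our knowledge the Berger solution has remained the only non-round type-I example with positive curvature operator on a sphere. Compare the list of examples on $\Sph^3$ in \cite{BBLL}.

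The second line concerns rigidity. By a theorem of Ni \cite{Ni}, extended in \cite{LR}, a closed non-collapsed type-I solution with positive curvature operator is a space form. Cheng and Zhang \cite{CZ} removed the non-collapsing assumption in even dimensions. They also proved that a complete, noncompact, nonflat type-I solution of dimension three is a quotient of the round cylinder. This leaves the closed collapsed solutions of odd dimension, and in particular those on $\Sph^3$.

We show that in this remaining case there is a continuum of solutions, and in dimension three we find all of them. For $w\in(0,\infty)^{m+1}$ let $\xi_w$ be the vector field on $\Sph^{2m+1}\subset\C^{m+1}$ with flow $z_l\mapsto e^{\sqrt{-1}w_lr}z_l$.

\begin{theorem}\label{main1}
For every $m\ge1$ and $w\in(0,\infty)^{m+1}$ there is a collapsed type-I ancient solution $g_w(t)$ on $\Sph^{2m+1}$ with the following properties.
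\begin{enumerate}
\item It has positive curvature operator and is invariant under the standard torus $\mathsf T^{m+1}$.
\item As $t\to-\infty$, the length of $\xi_w$ tends to a positive constant. The metric transverse to $\xi_w$, divided by $|t|$, converges modulo diffeomorphisms to a shrinking K\"ahler--Ricci soliton.
\item $g_w$ and $g_{w'}$ are inequivalent unless $w'$ is a multiple of a permutation of $w$.
\item If all weights are equal, $g_w$ is the Berger solution of \cite{BKN}. Otherwise it is not homogeneous.
\end{enumerate}
\end{theorem}

In particular, \emph{$\Sph^{15}$ carries a seven-parameter family of inequivalent type-I ancient solutions with positive curvature operator.} By \cite{BW} each of them shrinks to a round point.

\begin{theorem}\label{main2}
A type-I ancient solution on $\Sph^3$ either has constant curvature or is equivalent to $g_{(1,p)}$ for exactly one $p\in[1,\infty)$.
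\end{theorem}

Three-dimensional ancient solutions have nonnegative curvature, so a closed simply connected one lives on $\Sph^3$ by \cite{H82,H86}. Together with the result of Cheng and Zhang this gives the following.

\begin{corollary}
The universal cover of a complete three-dimensional type-I ancient solution is equivalent to flat $\R^3$, the round $\Sph^2\times\R$, the round $\Sph^3$, or some $g_{(1,p)}$.
\end{corollary}

Section 2 collects formulae for metrics with a Killing field. In Section 3 we attach a collapsed ancient solution to any transverse shrinking soliton. The method is an unstable manifold construction. It was used for homogeneous collapse in \cite{PS}; for smooth compact backward limits see \cite{CM,Li}. Section 4 applies it to the solitons on weighted spheres, which go back to Wu \cite{Wu}, Futaki--Ono--Wang \cite{FOW} and He--Sun \cite{HS}. A curvature computation needed there is left to the Appendix. In Section 5 we produce a Killing field on an arbitrary non-round type-I solution on $\Sph^3$. The idea of finding it through a heat equation for vector fields is Brendle's \cite{Br}. Section 6 finishes the classification, using Hamilton's method for surfaces \cite{H88}. Two-dimensional orbifold solitons play a similar role at spatial infinity in Tran's work on steady K\"ahler solitons \cite{Tr}.

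We do not know whether, for $m\ge2$, the $g_w$ exhaust the non-round type-I solutions with positive curvature operator on $\Sph^{2m+1}$.

\section{Preliminaries}

\subsection{}
Let $M^{n+1}$, $n\ge2$, be closed and connected. Let $\xi$ be a nowhere vanishing vector field which is Killing for some metric. A \emph{basic} tensor is a $\xi$-invariant section of a tensor bundle of $TM/\R\xi$. Locally it is a tensor on the space of orbits. A \emph{connection} is a $\xi$-invariant $1$-form $\eta$ with $\eta(\xi)=1$, and its curvature $F=d\eta$ is basic. Every $\xi$-invariant metric has the form
\[
g=b+e^{2u}\eta^2,
\]
with a connection $\eta$, a basic function $u$, and a transverse (that is, basic) metric $b$. Put $e_0=e^{-u}\xi$ and let $e_1,\dots,e_n$ be an orthonormal frame of $\ker\eta$. In our convention $R_{ijij}$ is a sectional curvature. The structure equations give the standard formulae
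\begin{equation}\label{curv}
\begin{aligned}
R^g_{ijkl}&=R^b_{ijkl}-\tfrac14e^{2u}(2F_{ij}F_{kl}+F_{ik}F_{jl}-F_{il}F_{jk}),\\
R^g_{ijk0}&=-\tfrac12e^u(\nabla_kF_{ij}+2u_kF_{ij}+u_iF_{kj}-u_jF_{ki}),\\
R^g_{i0j0}&=-u_{ij}-u_iu_j+\tfrac14e^{2u}F_{ik}F_{jk},
\end{aligned}
\end{equation}
where derivatives are taken with respect to $b$.

For a transverse metric $h$, the volume measure $d\mu$ of $h+\eta^2$ does not depend on $\eta$, and transverse divergences integrate to zero. Adding $\cL_\xi^2$ to the transverse Laplacian makes it elliptic on $M$ without changing its action on basic tensors. Hence spectral theory, Schauder estimates, short time existence and maximum principles apply to basic tensors as on a closed manifold.

\subsection{}
Write $F^2_{ij}=F_{ik}F_{jk}$, $|F|^2=F_{ij}F_{ij}$ and $(\dv F)_j=\nabla_iF_{ij}$. By \eqref{curv}, the equation $\partial_tg=-2\Ric$ becomes (cf.\ \cite{Lo})
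\begin{equation}\label{red0}
\begin{aligned}
\partial_tb&=-2\Ric(b)+2\nabla^2u+2\,du\otimes du+e^{2u}F^2,\\
\partial_tu&=\Delta u+|\nabla u|^2-\tfrac14e^{2u}|F|^2,\qquad
\partial_t\eta=\dv F+3\,\iota_{\nabla u}F.
\end{aligned}
\end{equation}
Let $Z$ be a basic vector field, lifted to $\ker\eta$, and let $\psi$ be a basic function. The Lie derivative of $(b,u,\eta)$ along $Z+\psi\xi$ is $(\cL_Zb,\,Zu,\,\iota_ZF+d\psi)$. Adding such a term to the equations changes a solution by a family of diffeomorphisms preserving $\xi$. We call this a \emph{change of gauge by $Z+\psi\xi$}.

Throughout, $\tau=-t=e^{-s}$. Change gauge by $-\nabla u$ and put $b=\tau h$. With all operations now taken with respect to $h$, we get
\begin{equation}\label{red}
\begin{aligned}
\partial_sh&=-2\Ric(h)+h+2\,du\otimes du+e^{s+2u}F^2,\\
\partial_su&=\Delta u-\tfrac14e^{s+2u}|F|^2,\qquad
\partial_s\eta=\dv F+2\,\iota_{\nabla u}F.
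\end{aligned}
\end{equation}

\subsection{}
A \emph{soliton triple} $(\xi,h_0,\eta_0)$ consists of $\xi$, a transverse metric and a connection such that, for some basic function $f$,
\begin{equation}\label{sol}
\Ric(h_0)+\nabla^2f=\tfrac12h_0,\qquad \delta_f\,d\eta_0=0.
\end{equation}
Here $\delta_f=-\dv+\iota_{\nabla f}$ is the adjoint of $d$ in $L^2(e^{-f}d\mu)$. Let $\Delta_f=\Delta-\nabla_{\nabla f}$.

Given the first equation, the second can always be solved. Indeed, on basic $1$-forms $d\delta_f+\delta_fd=\frac12-\Delta_f$ is invertible. Take any connection $\eta$ and solve $(d\delta_f+\delta_fd)a=-\delta_fd\eta$. Applying $\delta_f$ shows that $\delta_fa$ is constant, so $\eta_0=\eta+a$ works.

On basic symmetric $2$-tensors let $Lk=\Delta_fk+2\Rm(k)$, where $\Rm(k)_{ij}=R_{ipjq}k_{pq}$. This operator is self-adjoint in $L^2(e^{-f}d\mu)$, and its spectrum is discrete and bounded above. We shall use the usual soliton identities
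\begin{equation}\label{ids}
L\Ric=\Ric,\qquad \nabla R=2\Ric(\nabla f),\qquad R+|\nabla f|^2-f=\text{const}.
\end{equation}

\section{Type-I ancient solutions over a transverse shrinking soliton}

Fix a soliton triple and $\alpha\in(0,1)$. Choose $\frac12<\beta<\gamma<1$ such that $L$ has no eigenvalue in $[\beta,1)$.

\begin{theorem}\label{exist}
There is a collapsed type-I ancient solution $g(t)$, $t\le t_0$, on $M$ which, up to diffeomorphisms preserving $\xi$, has the form
\[
\tau h+e^{2u}\eta^2,\qquad \|(h-h_0,\,u,\,\eta-\eta_0)\|_{C^{2,\alpha}}\le C\tau^{-\gamma}.
\]
It is invariant under every diffeomorphism preserving $(\xi,h_0,\eta_0)$.
\end{theorem}

\begin{remark}
The theorem applies to every circle bundle over a compact shrinking soliton and to every compact Sasaki--Ricci soliton. Theorem 5.1 of \cite{BKN} treats a K\"ahler--Einstein base, with $d\eta_0$ a multiple of the K\"ahler form.
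\end{remark}

Write $h=h_0+k$, $\eta=\eta_0+a$ and $Q=(k,u,a)$. Let $W^l=h^{ij}(\Gamma(h)-\Gamma(h_0))^l_{ij}$ be DeTurck's vector field. In \eqref{red} change gauge by $W-\nabla f-(\delta_fa)\xi$, where $\nabla f$ and $\delta_f$ refer to $h_0$. By \eqref{sol} the result is
\begin{equation}\label{sys}
\begin{gathered}
\partial_sk=Lk+\cN_1,\qquad \partial_su=\Delta_fu+\cN_2,\\
\partial_sa=(\Delta_f-\tfrac12)a+B(k,u)+\cN_3.
\end{gathered}
\end{equation}
Here $B$ is a fixed linear operator of first order, and $\cN=\cN^0(Q)+e^s\cN^1(Q)$. The term $\cN^0$ is a smooth function of the $2$-jet of $Q$ vanishing to second order at $0$, and $\cN^1$ is a smooth function of the $1$-jet. The system is quasilinear, and strongly parabolic for small $k$.

On a time interval $I\subset(-\infty,0]$, let $|\cdot|_s$ and $|\cdot|_s'$ be the parabolic $C^{2,\alpha}$ and $C^\alpha$ norms on $M\times(I\cap[s-1,s])$. Put $\|Q\|_\nu=\sup_Ie^{-\nu s}|Q|_s$, and define $\|\cdot\|'_\nu$ likewise. When $|Q|_s$ and $|Q'|_s$ are small,
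\begin{equation}\label{nonlin}
|\cN(0)|'_s\le Ce^s,\qquad
|\cN(Q)-\cN(Q')|_s'\le C(e^s+|Q|_s+|Q'|_s)\,|Q-Q'|_s.
\end{equation}
Let $\Pi$ be the projection onto the eigenspaces of $L$ with eigenvalue at least $1$.

\begin{lemma}\label{linear}
Regard \eqref{sys} as a linear system with given $\cN$, and let $\nu\in\{\beta,\gamma\}$. The following hold with $C$ independent of $I$.

{\rm(1)} For $I=(-\infty,s_0]$ there is a linear solution operator with $\|Q\|_\nu\le C\|\cN\|_\nu'$.

{\rm(2)} For $I=[s_1,s_2]$ every solution satisfies
\[
\|Q\|_\nu\le C\Big(e^{-\nu s_1}\|Q(s_1)\|_{C^{2,\alpha}}+\|\cN\|'_\nu+\sup_Ie^{-\nu s}\|\Pi k(s)\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
For (1) set
\[
k(s)=\int_{-\infty}^se^{(s-r)L}(1-\Pi)\cN_1\,dr-\int_s^{s_0}e^{(s-r)L}\Pi\cN_1\,dr.
\]
The eigenvalues in the first integral are less than $\nu$, and those in the second are greater than $\nu$. So $\|k(s)\|_{L^2}\le Ce^{\nu s}\|\cN\|'_\nu$, and the Schauder estimates bound $\|k\|_\nu$. The operators $\Delta_f$ and $\Delta_f-\frac12$ are nonpositive. Hence $u$, and then $a$, are obtained by integrating from $-\infty$, and they obey the same bound. For (2), apply Duhamel's formula from $s_1$ to $(1-\Pi)k$, $u$ and $a$ in turn, and use the Schauder estimates up to the initial time.
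\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $I=(-\infty,s_0]$. By \eqref{nonlin}, $\|\cN(0)\|_\gamma'\le Ce^{(1-\gamma)s_0}$, and $\cN$ has Lipschitz constant at most $Ce^{\gamma s_0}$ on the ball $\|Q\|_\gamma\le1$. For very negative $s_0$, the composition of $\cN$ with the solution operator is a contraction of this ball. The fixed point $Q$ solves \eqref{sys}. It is smooth by parabolic regularity, and it has the symmetries of the triple by uniqueness.

Undoing the changes of gauge gives a Ricci flow for $t\le t_0=-e^{-s_0}$. By \eqref{curv}, $|\Rm|\le C/\tau$. The total volume is $O(\tau^{n/2})=o(\tau^{(n+1)/2})$, so the solution is collapsed.
\end{proof}

When $h_0$ is positively curved, this solution attracts all flows which start close enough to the soliton. We shall use this fact both for the curvature of $g_w$ and for the classification.

\begin{proposition}\label{attract}
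Assume that $h_0$ has positive sectional curvature and that $t_0$ is sufficiently negative. Let $G_j=\sigma_jh_j+e^{2u_j}\eta_j^2$ be smooth $\xi$-invariant metrics with $\sigma_j\to\infty$ and
\[
\|(h_j-h_0,\,u_j,\,\eta_j-\eta_0)\|_{C^{2,\alpha}}=O(\sigma_j^{-\gamma}).
\]
Then there are $t_j\to-\infty$ such that, for large $j$, the Ricci flow with $g_j(t_j)=G_j$ exists on $[t_j,t_0]$. For each $t\le t_0$, $g_j(t)\to g(t)$ in $C^2$ modulo diffeomorphisms.
\end{proposition}

\begin{proof}
We first show that the range of $\Pi$ is $\R\Ric$. Let $Lk=\lambda k$ with $\lambda\ge1$ and $k\ne0$. Take the least $c>0$ with $-c\Ric\le k\le c\Ric$. After changing the sign of $k$ if necessary, $P=c\Ric-k\ge0$ has a null vector $v\neq0$ at some point $x$. By \eqref{ids}, at $x$,
\[
(\Delta_fP)(v,v)+2\Rm(P)(v,v)=-(\lambda-1)c\Ric(v,v).
\]
Both terms on the left are nonnegative, and the second is positive unless $P(x)=0$. Thus $\lambda=1$ and $P(x)=0$. The trace of $LP=P$ gives $\Delta_f\tr P\le\tr P$, so $P\equiv0$ by the strong maximum principle.

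Let $Q=(k,u,a)$ be the fixed point found above. For $\tau\in[\sigma_j/2,2\sigma_j]$,
\[
\Big\langle\frac{\sigma_j}{\tau}h_j-h_0-k(-\log\tau),\,\Ric\Big\rangle_{L^2}
=\Big(\frac{\sigma_j}{\tau}-1\Big)\int Re^{-f}d\mu+O(\sigma_j^{-\gamma}).
\]
So the left side vanishes at some $\tau_j=\sigma_j(1+O(\sigma_j^{-\gamma}))$. Put $t_j=-\tau_j=-e^{-s_j}$. Let $Q_j$ solve \eqref{sys} with $Q_j(s_j)=(\frac{\sigma_j}{\tau_j}h_j-h_0,u_j,\eta_j-\eta_0)$, and let $D=Q_j-Q$. Then $D(s_j)=O(e^{\gamma s_j})$, and the first component $D_1$ satisfies $\Pi D_1(s_j)=0$.

Consider an interval $[s_j,s']$, $s'\le s_0$, on which $\|D\|_\beta\le1$. There \eqref{nonlin} gives $|\cN(Q_j)-\cN(Q)|_s'\le Ce^{2\beta s}\|D\|_\beta$. Since $2\beta>1$,
\[
\|\Pi D_1(s)\|_{L^2}\le C\|D\|_\beta\int_{s_j}^se^{s-r}e^{2\beta r}dr\le Ce^{2\beta s}\|D\|_\beta.
\]
Lemma \ref{linear}(2) now yields
\[
\|D\|_\beta\le O(e^{(\gamma-\beta)s_j})+Ce^{\beta s_0}\|D\|_\beta,
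\]
where $C$ does not depend on the $G_j$. Choose $s_0$ with $Ce^{\beta s_0}\le\frac12$. By continuity in $s'$, the solution $Q_j$ exists up to $s_0$ for large $j$, and $\|D\|_\beta\to0$. Undoing the changes of gauge proves the claim.
\end{proof}

\section{Ancient solutions with positive curvature operator on $\Sph^{2m+1}$}

On a K\"ahler manifold write $\Lambda^2=\Lambda_+\oplus\Lambda_-$ for the splitting into $J$-invariant and $J$-anti-invariant $2$-vectors. The curvature operator vanishes on $\Lambda_-$. No nonzero decomposable $2$-vector lies in $\Lambda_-$. So if the curvature operator is positive on $\Lambda_+$, the sectional and bisectional curvatures are positive.

For a transverse K\"ahler soliton let $\omega=h_0(J\cdot,\cdot)$, $\rho=\Ric(J\cdot,\cdot)$ and $K=J\nabla f$. Since $K$ is a transverse Killing field,
\begin{equation}\label{rho}
\rho_{ij}=\tfrac12\omega_{ij}-\nabla_iK_j,\qquad
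\nabla_k\rho_{ij}=-\nabla_k\nabla_iK_j=R_{ijkl}K_l.
\end{equation}
Taking a trace gives $\delta_f\rho=0$.

\begin{proposition}\label{weighted}
For each $w$ there is a $\mathsf T^{m+1}$-invariant soliton triple $(\xi,h_0,\eta_0)$ on $\Sph^{2m+1}$ with the following properties: $\xi$ is a positive multiple of $\xi_w$, $h_0$ is K\"ahler with curvature operator positive on $\Lambda_+$, and $d\eta_0=\rho$.
\end{proposition}

Solitons with positive bisectional curvature are given by \cite[Theorem 1.2]{HS}. For the stronger positivity we use the following theorem of He \cite{He}; see also \cite[\S\S1--2]{HS}. \emph{Let a compact Sasaki manifold have positive transverse bisectional curvature. After a transverse homothety, the Sasaki--Ricci flow exists for all time. Along a sequence of times it converges smoothly, modulo diffeomorphisms, to a gradient shrinking Sasaki--Ricci soliton with positive transverse bisectional curvature.} This flow fixes the Reeb field and moves the transverse metric by the normalized K\"ahler--Ricci flow.

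\begin{proof}
Identify the sphere radially with the ellipsoid $\sum w_l|z_l|^2=1$. The Euclidean metric induces a transverse metric $b$ for $\xi_w$, which is the K\"ahler quotient metric. The form $\sum(x_ldy_l-y_ldx_l)$ equals $1$ on $\xi_w$, and its differential is twice the K\"ahler form of $b$. So $b$ is the transverse metric of a Sasaki structure with Reeb field $\xi_w$.

On the complex subspace orthogonal to $\xi_w$ and $J\xi_w$, the second fundamental form of the ellipsoid is the positive Hermitian form $A(Y,Z)=|\xi_w|^{-1}\operatorname{Re}\sum w_lY_l\bar Z_l$. For the induced metric one has $e^uF=2A'$ there, with $A'=A(J\cdot,\cdot)$. The Gauss equation and \eqref{curv} give
\[
R^b_{ijkl}=A_{ik}A_{jl}-A_{il}A_{jk}+2A'_{ij}A'_{kl}+A'_{ik}A'_{jl}-A'_{il}A'_{jk}.
\]
This is the Fubini--Study tensor of the inner product $A$. It is therefore positive on $\Lambda_+$.

Apply He's theorem, and scale the limit to a solution $h_0$ of the first equation in \eqref{sol}. The flow preserves torus invariance and, by \cite{H86}, nonnegativity of the transverse curvature operator. The $l$-th generator of the torus is a Killing field which vanishes on $\{z_l=0\}$, and there its derivative has norm $\sqrt2$. Along the convergent sequence these fields are thus bounded with all derivatives, so the torus actions subconverge smoothly. Actions of a compact group which are $C^1$-close are conjugate \cite{GK}. We may therefore assume that the limit is invariant under the standard torus and that its Reeb field is a positive multiple of $\xi_w$.

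By the strong maximum principle \cite{H86}, the image of the curvature operator of $h_0$ is the local holonomy algebra. As the bisectional curvature is positive, $h_0$ is locally irreducible and not Ricci flat. If it is locally symmetric, it is locally a complex projective space. Berger's classification \cite[Chapter 10]{Be} now shows that this algebra is $\mathfrak u(m)=\Lambda_+$.

Finally, $\omega=c\,d\eta$ for the limiting contact form $\eta$ and some $c>0$. By \eqref{rho}, $\eta_0=\frac12(c\eta-K^\flat)$ satisfies $d\eta_0=\rho$. Scale the Reeb field so that $\eta_0(\xi)=1$.
\end{proof}

Let $g_w$ be the solution which Theorem \ref{exist} attaches to this triple, continued to its singular time.

\begin{proof}[Proof of Theorem \ref{main1}]
Property (2) and the torus invariance follow from Theorem \ref{exist}. By Proposition \ref{positive} in the Appendix, the metrics $\sigma h_0+e^{-R/(4\sigma)}\eta_0^2$ have positive curvature operator for large $\sigma$. They satisfy the hypothesis of Proposition \ref{attract}, and Ricci flow preserves positivity. Hence $g_w(t)$ has nonnegative curvature operator.

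By the strong maximum principle and the holonomy classification (see \cite[Chapter 7]{CLN}), each de Rham factor of $g_w(t)$ is symmetric, is K\"ahler, or has positive curvature operator. On $\Sph^{2m+1}$ there is only one factor, and it is not K\"ahler. For very negative $t$ it is not Einstein, since by \eqref{curv} $\tau\Ric(e_0,e_0)\to0$ while $\tau R\ge c>0$. So the curvature operator is positive for such $t$, and hence for all $t$. This proves (1).

Let $Y$ be a Killing field of all the metrics $g_w(t)$ whose length stays bounded as $t\to-\infty$. By \eqref{red0} and $\Ric(h_0)>0$, we have $\partial_tb\le-cb/\tau$ for large $\tau$. Thus $b(Y,Y)\to\infty$ wherever $Y$ is not tangent to $\xi$. So $Y=\psi\xi$, and the Killing equation forces $\psi$ to be constant. An equivalence between $g_{w'}$ and $g_w$ therefore carries $\xi_{w'}$ to a multiple of $\xi_w$. The fixed set of the time-$r$ map of $\xi_w$ is a sphere of dimension $2\,\#\{l:rw_l\in2\pi\Z\}-1$. These dimensions determine the weights with multiplicity, beginning with the largest. This proves (3).

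The same argument shows that isometries of the solution preserve $\pm\xi$. If they act transitively, all orbits of $\xi$ have the same period, so the weights are equal. Conversely, for equal weights the triple is $\mathsf U(m+1)$-invariant. Then $g_w$ is a non-round ancient solution of the ODE system in \cite[\S5]{BKN}, which proves (4).
\end{proof}

\section{A Killing field on three-dimensional type-I solutions}

In this section and the next, $g(t)$ is a type-I ancient solution on $M=\Sph^3$ with singular time $0$, and it does not have constant curvature. Our aim here is the following.

\begin{theorem}\label{killing}
There is a nowhere vanishing vector field $\xi$ which is Killing for every $g(t)$.
\end{theorem}

\subsection{}
By the Hamilton--Ivey estimate the sectional curvature is nonnegative. For $\tau\ge1$,
\begin{equation}\label{bounds}
|\nabla^j\Rm|\le C_j\tau^{-1-j/2},\qquad \operatorname{diam}\le C\sqrt\tau,\qquad R\ge c/\tau.
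\end{equation}
The first bound is Shi's estimate. The second follows from $\frac{d}{dt}\operatorname{dist}\ge-C\tau^{-1/2}$ \cite[\S17]{H95}. For the third, $\max R\ge c/\tau$ because the curvature blows up at time $0$. The Harnack inequality \cite{H93} and the diameter bound then give $\min R(t/2)\ge c\max R(t)$.

We work with the \emph{rescaled flows} $\sigma^{-1}g(\sigma t)$ on a fixed compact subinterval of $(-\infty,0)$. The constants $C,c,\theta$ depend neither on $\sigma$ nor on the interval. The symbol $o(1)$ denotes a quantity tending to zero as $\sigma\to\infty$ with the interval fixed, uniformly in all other data. We write $V(t)$ for the volume and $\overline\varphi$ for the average of a function $\varphi$.

There is no lower bound for the injectivity radius. However, pulling back by the exponential map to balls of a fixed radius gives flows of bounded geometry. Interior estimates are therefore uniform, and we can take smooth \emph{local limits} as $\sigma\to\infty$. Any two points are joined by a chain of boundedly many such balls.

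Let $\Box=D_t-\Delta$, where $D_t$ is the metric-compatible time derivative. On vector fields $D_tX=\partial_tX-\Ric(X)$. Suppose that $v\ge0$ solves $\Box v=Rv$ on $[2t,t]$. The local parabolic Harnack inequality along chains gives $\sup v(3t/2)\le C\inf v(t)$. With the maximum principle this gives
\begin{equation}\label{mv}
\sup v\le C\,\overline v
\end{equation}
at time $t$. In the same way, \eqref{mv} holds at time $2t$ for nonnegative solutions of $-\partial_tv=\Delta v-Rv$ on $[2t,t]$.

\begin{lemma}\label{split}
For very negative $t$ the least eigenvalue of $\Ric$ is simple, with a smooth unit eigenvector field $e$. On the rescaled flows
\[
\Ric=\tfrac R2(g-e\otimes e)+o(1),\qquad \nabla e=o(1),\qquad D_te=o(1),
\]
together with all spatial derivatives.
\end{lemma}

\begin{proof}
Let $\lambda$ be the least eigenvalue. Suppose that $\Ric\ge\delta Rg$ along a sequence $t\to-\infty$, for some $\delta>0$. Then this holds at all times \cite{H82}. But a compact three-dimensional ancient solution with such a pinching has constant curvature \cite{BHS}. Hence $\tau\min\lambda\to0$.

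Take a local limit at points where $\tau\lambda\to0$. It has nonnegative curvature, $R>0$, and a null Ricci direction at its center. By \cite{H86} it is locally the product of a surface and a static line. Following chains of balls we find $\tau\max\lambda\to0$. So every local limit is such a product, and the estimates follow. The sign of $e$ can be chosen globally because $M$ is simply connected.
\end{proof}

A bounded solution of any of the linear equations below, with initial time $t_1$, has gradient $O((t-t_1)^{-1/2})$. Splitting it into components along $e$ and $e^\perp$ therefore creates errors of size $o(1)(t-t_1)^{-1/2}$ in the equations. We write $\approx$ for equality up to such errors. They are integrable in time, so by the maximum principle they change solutions by $o(1)$.

\begin{lemma}\label{decay}
There is $\theta\in(0,1)$ such that the following hold on $[2t,t]$ for all very negative $t$.

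{\rm(1)} If $\Box\psi=0$, then $\osc\psi(t)\le\theta\osc\psi(2t)$.

{\rm(2)} If $\Box Y=0$, $|Y|\le1$ and $|\langle Y,e\rangle|\le\frac12$, then $|Y(t)|\le\theta$.
\end{lemma}

\begin{proof}
Rescale to $[-2,-1]$. If (1) fails, there are solutions $0\le\psi_i\le1$ with $\sigma_i\to\infty$ and $\osc\psi_i(-1)\to1$. A local limit at points where $\psi_i(-1)\to1$ is identically $1$, by the strong maximum principle. Following chains of balls gives $\psi_i(-1)\to1$ uniformly, a contradiction.

If (2) fails, then in some local limit $|Y|$ attains its maximum $1$ at the final time. Since $\Box|Y|^2=-2|\nabla Y|^2$, the limit $Y$ is a parallel unit field. So $\Ric(Y)=0$ and $Y=\pm e$, again a contradiction.
\end{proof}

Let $\Lambda=2^N$. On a rescaled flow let $\Box Y=0$, with $Y\perp e$ and $|Y|\le1$ at time $-\Lambda$. Then $\Box\langle Y,e\rangle\approx0$. For large $\sigma$, applying (2) successively to $Y,\theta^{-1}Y,\dots$ gives
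\begin{equation}\label{horiz}
\langle Y,e\rangle=o(1),\qquad |Y(-2^j)|\le\theta^{N-j}\quad(0\le j\le N).
\end{equation}

\begin{lemma}\label{field}
There is a nonzero ancient solution $X$ of $\Box X=0$ such that, with $\ell(t)=\sup|X(t)|$, we have $\sup|X/\ell-e|\to0$ and $\ell(2t)/\ell(t)\to1$ as $t\to-\infty$. The function $\ell$ is nonincreasing.
\end{lemma}

\begin{proof}
The supremum of $|X|$ is nonincreasing for any solution. On a rescaled flow over $[-2,-1]$ write $X=\psi e+Y$ with $Y\perp e$. When $\psi>0$ put $r=(\osc\psi+\sup|Y|)/\min\psi$. Suppose that $\min\psi(-2)=1$ and $r(-2)\le1$. Then $|X|\le2$, $\Box\psi\approx0$ and $\Box Y\approx0$. The maximum principle, Lemma \ref{decay}(1) and \eqref{horiz} give
\[
\min\psi(t)\ge1-o(1),\qquad r(t)\le r(-2)+o(1),\qquad r(-1)\le\theta r(-2)+o(1).
\]
On the original flow let $X_j$ be the solution with $X_j(-2^j)=e$. Iterate these inequalities over dyadic intervals. We obtain a time $t_*$ and a function $\delta(t)$, independent of $j$, with $\delta(t)\to0$ as $t\to-\infty$ and
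\[
r_j(t)\le\delta(t),\qquad \sup|X_j(2t)|\le(1+\delta(t))\sup|X_j(t)|
\]
for $-2^{j-1}\le t\le t_*$. Normalize so that $\sup|X_j(t_*)|=1$, and take a subsequential limit.
\end{proof}

\subsection{}
The gradient estimate gives $|\cL_Xg|\le C\ell\,\tau^{-1/2}$. We shall show that $\cL_Xg$ decays forward in time strictly faster than this bound allows it to come from $t=-\infty$. Two lemmas are needed. The superscript $\perp$ denotes projection to $e^\perp$.

\begin{lemma}\label{poincare}
On the rescaled flows every smooth function $\psi$ satisfies
\[
\osc\psi\le C\sqrt\tau\,\sup|\nabla^\perp\psi|+o(1)\sup|\nabla\psi|.
\]
\end{lemma}

\begin{proof}
By scaling take $t=-1$, and fix $\delta\in(0,1)$. On $[-1,-\delta^2]$ the $1$-form $e^\flat$ is independent of time up to $o(1)$. By \eqref{bounds}, any two points are joined by a curve of $g(-\delta^2)$-length at most $C\delta$. With respect to $g=g(-1)$ this curve has length at most some $C_\delta$, and the integral of $|e^\flat|$ along it is at most $C\delta+o(1)$. Put $P=C_\delta/\delta$. For large $\sigma$, the metric $g'=g+P^2e^\flat\otimes e^\flat$ then has diameter at most $CP\delta$.

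Since $P$ is fixed, the Levi-Civita connections and the Ricci tensors of $g'$ and $g$ differ by $o(1)$. Let $\zeta:[0,1]\to M$ be a minimizing $g'$-geodesic. Its speed is at most $CP\delta$, so $|e^\flat(\dot\zeta)|\le C\delta$. Moreover $|\dot\zeta^\perp|$ is constant up to $o(1)$. The second variation formula gives
\[
\pi^2\ge\int_0^1\sin^2(\pi r)\Ric_{g'}(\dot\zeta,\dot\zeta)\,dr\ge c\sup|\dot\zeta^\perp|^2-o(1).
\]
Integrating $d\psi$ along $\zeta$, we get $\osc\psi\le C\sup|\nabla^\perp\psi|+C\delta\sup|\nabla\psi|$ for large $\sigma$. As $C$ does not depend on $\delta$, the lemma follows.
\end{proof}

\begin{lemma}\label{gap}
Let $\Lambda=2^N\ge8$. On a rescaled flow let $\Box\varphi\approx R\varphi$ on $[-2\Lambda,-1]$, with $|\varphi(-2\Lambda)|\le1$. Then
\[
\sup|\varphi(-1)|\le C|\overline\varphi(-1)|+C\theta^N\sqrt\Lambda+o(1).
\]
\end{lemma}

\begin{proof}
We may assume $\Box\varphi=R\varphi$. Let $\psi$ solve $\partial_t\psi=-\Delta\psi$ on $[-2\Lambda,-2]$, with arbitrary smooth data $|\psi(-2)|\le1$. Then $|\psi|\le1$, and both $\int\varphi\,dV$ and $\int\varphi\psi\,dV$ are constant in time. For $t\le-4$ the field $Z=\nabla\psi$ and its derivative are bounded by $C$, and
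\[
-D_tZ=\Delta Z-2\Ric(Z).
\]
For $Y$ as in \eqref{horiz}, Lemma \ref{split} gives
\[
\frac d{dt}\int\langle Y,Z\rangle\,dV=\int(2\Ric-Rg)(Y,Z)\,dV=o(1)V(-1).
\]
Integrate over $[-\Lambda,-4]$ and take the supremum over the initial data of $Y$. By \eqref{horiz},
\[
\int|Z^\perp|\,dV\Big|_{t=-\Lambda}\le(C\theta^N+o(1))V(-1).
\]
On $[-2\Lambda,-\Lambda]$ we have $-D_tZ^\perp=\Delta Z^\perp-RZ^\perp+o(1)$. So $|Z^\perp|\le v+o(1)$, where $-\partial_tv=\Delta v-Rv$ and $v=|Z^\perp|$ at time $-\Lambda$. The integral of $v$ is constant. Hence \eqref{mv} and Lemma \ref{poincare} give
\[
\osc\psi(-2\Lambda)\le C\theta^N\sqrt\Lambda\,\frac{V(-1)}{V(-2\Lambda)}+o(1).
\]
Evaluating $\int\varphi\psi\,dV$ at time $-2\Lambda$, we obtain
\[
\Big|\int\varphi\psi\,dV\Big|\le\Big|\int\varphi\,dV\Big|+\big(C\theta^N\sqrt\Lambda+o(1)\big)V(-1).
\]
Since $\psi(-2)$ is arbitrary, the right side bounds $\int|\varphi|\,dV$ at time $-2$. To conclude, apply \eqref{mv} to the solution of $\Box v=Rv$ with $v(-2)=|\varphi(-2)|$, which dominates $|\varphi|$.
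\end{proof}

\begin{proof}[Proof of Theorem \ref{killing}]
Take $X$ from Lemma \ref{field}. Since $\partial_tX=\Delta X+\Ric(X)$, the tensor $\cL_Xg$ solves the Lichnerowicz heat equation $\Box k=2\Rm(k)$; see \cite{Br}. On a rescaled flow let $k$ be a constant multiple of $\cL_Xg$ with $|k(-2\Lambda)|\le1$. Decompose it orthogonally as
\[
k=\varphi\,(g-e\otimes e)+k',
\]
and let $k^\circ$ be the component of $k'$ in $e^\perp\otimes e^\perp$, which is trace free. In dimension three $\Ric$ determines $\Rm$, so Lemma \ref{split} gives
\[
\Box\varphi\approx R\varphi,\qquad \Box k'\approx-Rk^\circ.
\]
Since $\langle k^\circ,k'\rangle\ge0$, it follows that $|k'|\le1+o(1)$. Also $\tr k=2\varphi+k'(e,e)$ is a divergence, so $|\overline\varphi|\le1$ for large $\sigma$. By Lemma \ref{gap},
\[
\sup|k(-1)|\le C+C\theta^N\sqrt\Lambda+o(1)\le\tfrac14\sqrt{2\Lambda},
\]
provided that we first fix $N$ large and then take $\sigma$ large.

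On the original flow put $z(t)=\sqrt\tau\,\sup|\cL_Xg|/\ell(t)$. This function is bounded. The last estimate and Lemma \ref{field} give $z(t)\le\frac12z(2\Lambda t)$ for all very negative $t$. Iterating, we find $z(t)=0$. So $X$ is Killing, and therefore $\partial_tX=\Delta X+\Ric(X)=0$. By uniqueness for Ricci flow, $\xi=X$ is Killing at all later times as well. It has no zeros by Lemma \ref{field}.
\end{proof}

\section{Classification of type-I ancient solutions on $\Sph^3$}

We first determine the backward limit and the rate of convergence.

\begin{proposition}\label{limit}
After a parabolic rescaling of $g$ and a scaling of $\xi$, there is a soliton triple $(\xi,h_0,\eta_0)$, with positive curvature and $d\eta_0=\rho$, for which the following holds. For very negative $t$, $g(t)$ is isometric to a metric $\tau h+e^{2u}\eta^2$ with
\[
\|(h-h_0,\,u,\,\eta-\eta_0)\|_{C^3}=O(\tau^{-\gamma})\qquad\text{for every }\gamma<1.
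\]
\end{proposition}

\begin{proof}
Write $g=b+e^{2u}\eta^2$ and $b=\tau h$, and fix a transverse orientation. By Lemma \ref{field}, $c\le e^u\le C\tau^{1/4}$ and $\osc u\to0$. On the rescaled flows, interior estimates for $X$ and interpolation show that $\nabla u$ and $e_0-e$ are $o(1)$ with all derivatives. The same holds for $e^uF$, which is the horizontal part of $de_0^\flat$. By \eqref{curv} and \eqref{bounds}, the curvature of $h$ lies between positive constants and has bounded derivatives. Local estimates for basic tensors with respect to $h$ are therefore uniform in time.

\emph{Step 1: the curvature of the connection.} Write $F=\varphi\,dA_b=\chi\,dA_h$, so that $\chi=\tau\varphi$. The number $E=\int\eta\wedge d\eta=\int\chi\,d\mu$ does not depend on the connection, because basic $3$-forms vanish. The number $\cA_0=\int R_h\,d\mu$ does not depend on $h$, because its first variation is the integral of a divergence. Hence $\cA=\int d\mu$ stays between positive constants.

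By \eqref{red0}, $\partial_tF=\dv_b(\nabla\varphi+3\varphi\nabla u)\,dA_b$. On the rescaled flows this is a linear equation of the form
\[
\Box\varphi=R\varphi+o(1)\varphi+\langle o(1),\nabla\varphi\rangle.
\]
Since $\osc u\to0$, on the original flow $\overline\varphi=E/(\tau\cA)+o(1)\sup|\varphi|$. Put $y(t)=\sup|\chi|$. Lemma \ref{gap}, with $N$ fixed and large, gives
\[
y(t)\le C+\tfrac12(2\Lambda)^{-1/2}\,y(2\Lambda t)
\]
for all very negative $t$. Also $y\le C\sqrt\tau$, because $\sqrt\tau\,e^u\varphi\to0$. Iteration gives $y\le C$. By interior estimates all derivatives of $\chi$ are bounded too.

\emph{Step 2: the length of $\xi$.} From now on we use the gauge of \eqref{red}, and $R$ means $R_h$. We have
\[
\partial_su=\Delta u-\tfrac12e^{s+2u}\chi^2,
\]
and the last term is $O(e^{s/2})$. So $\max u$ is nonincreasing, and $\min u(s)\le\min u(s')+C$ for $s\le s'$. As $\osc u\to0$, the function $u$ converges to a constant when $s\to-\infty$. Scale $\xi$ to make this constant zero. The maximum principle then gives $-Ce^s\le u\le0$.

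Write $O_*$ for a basic tensor which, with all its covariant derivatives, is $O(e^{\gamma s})$ for every $\gamma<1$. If all derivatives are bounded, then by interpolation it suffices to check the decay in $C^0$. Thus
\[
u=O_*,\qquad \partial_sh=(1-R)h+O_*.
\]

\emph{Step 3: the transverse metric.} We have $\frac d{ds}\cA=\cA-\cA_0+O_*$. Integrating the derivative of $e^{-s}(\cA-\cA_0)$ from $s$ to a fixed time gives $\cA-\cA_0=O_*$.

Basic functions satisfy $\osc\psi\le C\sup|\Delta\psi|$ uniformly in $s$. Otherwise, local limits and the strong maximum principle give a contradiction as in Lemma \ref{decay}(1). So the basic function $f$ defined by
\[
\Delta f=\cA_0/\cA-R,\qquad \int f\,d\mu=0
\]
is bounded with all derivatives. Differentiate this equation, using $\partial_sR=\Delta R+R(R-1)+O_*$. The result is $\Delta(\partial_sf-\Delta f-f)=O_*$, and hence
\[
\partial_sf=\Delta f+f+c(s)+O_*
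\]
for some function $c(s)$. As in \cite{H88}, the trace free Hessian $H$ of $f$ then satisfies $\partial_sH=\Delta H+(1-2R)H+O_*$. Therefore
\[
(\partial_s-\Delta)|H|^2\le-2R|H|^2+Ce^{\gamma s}|H|\le-c|H|^2+Ce^{2\gamma s}.
\]
Since $H$ is bounded, the maximum principle with initial time tending to $-\infty$ gives $H=O_*$.

Change gauge by $-\nabla f$. Then $\partial_sh=-2H+O_*=O_*$. So $h$ converges smoothly to a transverse metric $h_0$ of positive curvature, and $h-h_0=O_*$. Consequently $f-f_0=O_*$ for the corresponding potential $f_0$. In the limit $H=0$ and $\Delta f_0=1-R$, which is the first equation of \eqref{sol}. By \eqref{ids}, the scalar curvature of $h_0$ is a constant multiple of $e^{f_0}$.

\emph{Step 4: the connection.} In the present gauge $\partial_sF=\dv(\nabla\chi-\chi\nabla f+2\chi\nabla u)\,dA_h$. Write $F=ve^{f_0}dA_{h_0}$. With respect to $h_0$,
\[
\partial_sv=e^{-f_0}\dv(e^{f_0}\nabla v)+O_*,\qquad \int ve^{f_0}d\mu=E.
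\]
The operator on the right is self-adjoint and nonpositive in $L^2(e^{f_0}d\mu)$, and its kernel consists of the constants. As $v$ is bounded, Duhamel's formula gives $v-v_0=O_*$ for a constant $v_0$. So $F=q\rho+O_*$ for a constant $q$.

Solve $\Delta\zeta=(v-v_0)e^{f_0}$ and put $a=\iota_{\nabla\zeta}dA_{h_0}$. Then $a=O_*$, and each connection $\eta(s)-a(s)$ has curvature $q\rho$. Call one of them $\eta_0$. Since $M$ is simply connected, $\eta-a=\eta_0+d\psi$ with $\psi$ basic. The diffeomorphism which moves each point $x$ along $\xi$ for time $-\psi(x)$ fixes all basic tensors and pulls $\eta$ back to $\eta_0+a$.

Finally $q\ne0$, since otherwise $\eta_0$ would be exact and nowhere zero. Replacing $\xi$ by $q\xi$ and $g(t)$ by $q^{-2}g(q^2t)$ makes $q=1$ and keeps $u=O_*$.
\end{proof}

The next lemma is the uniqueness of the teardrop and football solitons (cf.\ \cite{H88,Wu}) in the form that we need.

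\begin{lemma}\label{unique}
Let $(\xi,h_0,\eta_0)$ be a soliton triple on $\Sph^3$ with positive curvature and $d\eta_0=\rho$. Then $\xi$ is conjugate to some $\xi_w$, and the ratio of the weights determines the triple up to diffeomorphism.
\end{lemma}

\begin{proof}
If $f$ is constant, then $R=1$, and by \eqref{curv} the metric $h_0+2\eta_0^2$ has constant curvature $\frac18$. Its Killing field $\xi$ has constant length $\sqrt2$. So $\xi$ is a Hopf field, the weights are equal, and the triple is unique.

Suppose that $f$ is not constant. By \eqref{ids}, $\nabla R=R\nabla f$ and $|\nabla f|^2=\log R-R+\kappa$ for a constant $\kappa$. Lift $K=J\nabla f$ horizontally and put $\widetilde K=K+\frac R2\xi$. Since $\iota_K\rho=-\frac12dR$, the field $\widetilde K$ preserves the triple. Thus $\xi$ and $\widetilde K$ generate a two-torus of isometries of $h_0+\eta_0^2$.

An effective action of a two-torus on $\Sph^3$ is equivalent to the standard one. Its two singular orbits form the zero set of $K$, which is the critical set of $R$. So $R$ takes its extreme values $R_\pm$ on them, and $R_\pm-\log R_\pm=\kappa$. In particular $R_-<1<R_+$. Let $\partial_\pm$ be the $2\pi$-periodic generators of the two isotropy circles, signed so that they act by $J$ on the transverse planes. On the singular orbits $\nabla K=\frac12(1-R_\pm)J$. Hence
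\begin{equation}\label{weights}
\widetilde K-\frac{R_\pm}2\xi=\frac{1-R_\pm}2\,\partial_\pm,\qquad
\xi=\frac{(R_+-1)\partial_++(1-R_-)\partial_-}{R_+-R_-}.
\end{equation}
So $\xi$ has positive weights with sum $1$. Put $y=R_+-R_-=\log(R_+/R_-)$. The coefficient of $\partial_-$ is $\frac1y-\frac1{e^y-1}$. It tends to $\frac12$ as $y\to0$, and its derivative $-y^{-2}+\frac14\sinh^{-2}(y/2)$ is negative. The weights are therefore unequal, and their ratio determines $y$, $R_\pm$ and $\kappa$.

It remains to see that $\kappa$ determines the triple. Use $R$ as the parameter on a geodesic normal to the orbits. Along it the metric is $dR^2/(R^2|\nabla f|^2)$. On the orbits it is given by
\[
|\xi|^2=1,\qquad \langle\xi,\widetilde K\rangle=\tfrac R2,\qquad |\widetilde K|^2=|\nabla f|^2+\tfrac{R^2}4.
\]
With \eqref{weights}, this expresses $\xi$ and $h_0+\eta_0^2$ on the regular set in terms of $\kappa$ alone. Passing to the completion proves the lemma.
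\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{unique}, we may identify the triple of Proposition \ref{limit} with the triple of Proposition \ref{weighted} for some $w=(1,p)$, $p\ge1$. Proposition \ref{attract} then applies to metrics $G_j$ isometric to $g(-j)$. It gives numbers $a_j$ such that, for each $t\le t_0$, $g(t+a_j)\to g_w(t)$ modulo diffeomorphisms.

The volume of $g(t)$ decreases strictly from $\infty$ to $0$, by \eqref{bounds} and \cite{H82}. So $a_j$ converges to a number $a$ with $t_0+a<0$, and $g(t+a)$ is isometric to $g_w(t)$ for every $t\le t_0$. The sets of such isometries are compact and nonempty. By uniqueness for Ricci flow they shrink as $t$ decreases. Hence they have a common element, and $g$ is equivalent to $g_w$. The number $p$ is unique by Theorem \ref{main1}(3).
\end{proof}

\section{Appendix: the curvature of the approximate solutions}

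We prove the positivity used in Section 4. The length of $\xi$ below solves the equation for $u$ to first order. With this choice the mixed curvature terms complete a square, as they do in Hamilton's Harnack expression on a soliton \cite{H93}.

\begin{proposition}\label{positive}
Let $(\xi,h_0,\eta_0)$ be as in Proposition \ref{weighted}, and let $R$ be the scalar curvature of $h_0$. For small $\eps>0$ the metric $G=h_0+\eps e^{-\eps R/4}\eta_0^2$ has positive curvature operator.
\end{proposition}

\begin{proof}
By \eqref{ids}, $R=f-|K|^2+\text{const}$. Differentiate twice, using \eqref{rho} and $\nabla^2f=\frac12h_0-\Ric$. This gives
\[
\nabla_i\nabla_jR=f_{ij}-2f_{ik}f_{jk}+2R_{ikjl}K_kK_l=R_{ij}-2R_{ik}R_{jk}+2R_{ikjl}K_kK_l.
\]
Apply \eqref{curv} with $u=\frac12\log\eps-\frac\eps8R$ and $F=\rho$. Since $\rho_{ik}\rho_{jk}=R_{ik}R_{jk}$, we get
\begin{align*}
R^G_{ijkl}&=R_{ijkl}-\tfrac\eps4(2\rho_{ij}\rho_{kl}+\rho_{ik}\rho_{jl}-\rho_{il}\rho_{jk})+O(\eps^2),\\
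R^G_{ijk0}&=-\tfrac{\sqrt\eps}2R_{ijkl}K_l+O(\eps^{3/2}),\\
R^G_{i0j0}&=\tfrac\eps4R_{ikjl}K_kK_l+\tfrac\eps8R_{ij}+O(\eps^2).
\end{align*}
Write a $2$-vector as $\Phi=U'+Y\wedge e_0$, with $U'$ and $Y$ horizontal, and put $U=U'-\frac{\sqrt\eps}2Y\wedge K$. Then
\[
\Rm^G(\Phi,\Phi)=\Rm(U,U)+\eps S(U,U)+\tfrac\eps8\Ric(Y,Y)+O(\eps^{3/2})|\Phi|^2,
\]
where
\[
S(U,U)=-\tfrac18\big((\rho_{ij}U_{ij})^2+\rho_{ik}\rho_{jl}U_{ij}U_{kl}\big).
\]
Choose a unitary frame which diagonalizes $\Ric$, with eigenvalues $r_i>0$. For $U\in\Lambda_-$ we have $\rho_{ij}U_{ij}=0$ and $\sum_{k,l}\rho_{ik}\rho_{jl}U_{kl}=-r_ir_jU_{ij}$. So $S(U,U)=\frac18\sum r_ir_jU_{ij}^2$ is positive on $\Lambda_-$. On the other hand $\Rm$ is positive on $\Lambda_+$ and annihilates $\Lambda_-$. Writing $U=U_++U_-$, we conclude that
\[
\Rm^G(\Phi,\Phi)\ge(c-C\eps)|U_+|^2+c\eps\big(|U_-|^2+|Y|^2\big)-C\eps^{3/2}|\Phi|^2.
\]
For small $\eps$ this is positive unless $\Phi=0$.
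\end{proof}

\end{document}
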